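\documentclass[10pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,slashed,enumitem}
\setitemize{noitemsep,topsep=2pt}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\fE}{\mathbf E}
\newcommand{\fL}{\mathbf L}
\newcommand{\fS}{\mathbf S}
\newcommand{\fT}{\mathbf T}
\newcommand{\fA}{\mathbf A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\sH}{\mathsf H}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\sG}{\mathsf G}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
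\newcommand{\VERT}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\Ninf}{O(N^{-\infty})}

\begin{document}
\title{Mass generation in the Gross--Neveu model without cutoffs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the two-dimensional Gross--Neveu model with a large but finite number of flavors, with no ultraviolet or infrared cutoff and no smallness assumption on the renormalized 't~Hooft coupling. The model with zero bare mass is included. In that case the discrete chiral symmetry is spontaneously broken: the limit of the Schwinger functions is a mixture of two non-Gaussian pure phases, each of which satisfies the Osterwalder--Schrader axioms and has a mass gap. For an arbitrary number $N\geq2$ of flavors we remove the ultraviolet cutoff of the massless model on arbitrarily large tori, and we reduce the existence of a gap to a condition on a single scale.
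\end{abstract}

\tableofcontents

\section{Introduction}

In an asymptotically free theory the effective coupling constant is small at short distances and grows with the length scale. Renormalization group constructions follow this growth as long as the coupling stays small. To pass to infinite volume one usually adds a mass term which is large enough to stop the flow in time. This is the origin of the weak coupling hypothesis in the constructions of the Gross--Neveu model, in particular in the main theorem of Duch~\cite{Duc24}.

Gross and Neveu~\cite{GN74} predicted that the mass term is not needed. The massless model should break its discrete chiral symmetry and generate a mass by itself. We prove this prediction for the continuum model with sufficiently many flavors.

\subsection{Main results}

We use the real matrices
\[
\gamma_0=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\gamma_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \Gamma=\gamma_0\gamma_1 .
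\]
The Grassmann fields are column spinors $\psi_a$ and row spinors $\bar\psi_a$, $a\in\{1,\dots,N\}$. On a torus $\bT=\bR^2/(\bZ u+\bZ v)$ they are antiperiodic along $u$ and $v$. For a kernel $C$ on $\bR^2$ we write $C^\bT$ for its antiperiodization, and $\fE_C$ for the Gaussian expectation with $\fE_C\,\psi_a(x)\bar\psi_b(y)=\delta_{ab}C^\bT(x-y)$. A translation invariant kernel and its Fourier symbol are denoted by the same letter.

Fix an even Gevrey function $\chi:\bR\to[0,1]$ of order $3/2$ which equals one on $[-1/2,1/2]$ and is positive exactly on $(-1,1)$. For $p\in\bR^2$ let $\chi(p)=\chi(|p|)$. With $\bar\psi\psi=\sum_a\bar\psi_a\psi_a$, the model is defined by
\begin{equation}\label{eq:model}
C_\varepsilon(p)=\frac{\chi(\varepsilon p)}{i\slashed p},\quad
\cU(g,r)=\int\Big(\frac g{2N}(\bar\psi\psi)^2-r\,\bar\psi\psi\Big)dx,\quad
S_{\bT,\varepsilon}(F)=\frac{\fE_{C_\varepsilon}\big(Fe^{\cU(g_\varepsilon,r_\varepsilon)}\big)}{\fE_{C_\varepsilon}e^{\cU(g_\varepsilon,r_\varepsilon)}} .
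\end{equation}
If $r_\varepsilon=0$, it is invariant under the \emph{chiral transformation} $\psi\mapsto\Gamma\psi$, $\bar\psi\mapsto\bar\psi\Gamma$, which changes the sign of $\bar\psi\psi$.

An \emph{observable} $F$ is a polynomial in the fields $\psi_a(f),\bar\psi_a(f)$ smeared with Schwartz spinors. For a monomial with test functions $f_i$ we set $\|F\|=\prod_i\int\sup_{|y|\leq1}|f_i(x+y)|\,dx$, and for a polynomial we sum over its monomials. The translate of $F$ by $x\in\bR^2$ is $F_x$. Let $\Theta$ be the antilinear, order reversing map with
\[
\Theta\psi_a(x)=(\bar\psi_a(-x_0,x_1)\gamma_0)^{\rm t},\qquad
\Theta\bar\psi_a(x)=(\gamma_0\psi_a(-x_0,x_1))^{\rm t}.
\]
A functional $S$ is \emph{reflection positive} if $S(F\,\Theta F)\geq0$ for all $F$ supported in $x_0>0$.

Let $Q(x,y)=N^{-1}\sum_a\psi_a(x)\bar\psi_a(y)$. For a real $2\times2$ matrix kernel $\Phi$ which is a finite sum of tensor products of $C_c^\infty$ functions, let $O_\Phi=\tr(Q\Phi)$. Finally, $G_+=(\slashed\partial+1)^{-1}$, and $\bT_L$ is the square torus of side $L$.

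\begin{thm}\label{thm:main}
For every $h_0\geq0$ there is $N_0$ with the following property. For $N\geq N_0$ and $h\in[0,h_0]$ there are real parameters $g_\varepsilon,r_\varepsilon$, independent of the torus, with
\[
\lim_{\varepsilon\searrow0}g_\varepsilon\log(1/\varepsilon)=\frac{\pi N}{N-1},\qquad r_\varepsilon=0\ \text{ if }h=0,
\]
such that the statements below hold.
\begin{itemize}
\item[(A)] The limit $S(F)=\lim_{L\to\infty}\lim_{\varepsilon\searrow0}S_{\bT_L,\varepsilon}(F)$ exists for every observable $F$.
\item[(B)] We have $S=(S^++S^-)/2$. The functionals $S^\pm$ are normalized, reflection positive, invariant under translations, rotations and $U(N)$, and satisfy $|S^\pm(F)|\leq\|F\|$.
\item[(C)] There is $\mu>0$ such that for all compactly supported $F,F'$ and all $x\in\bR^2$
\[
|S^\pm(F_xF')-S^\pm(F)S^\pm(F')|\leq C_{F,F'}\,e^{-\mu|x|}.
\]
\item[(D)] If $h=0$, then $S^+\neq S^-$ and the chiral transformation exchanges $S^+$ and $S^-$. If $h\geq N^{-1/1000}$, then $S^+=S^-$. In both cases one can take $\mu=(\log N)^{-10}$.
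\item[(E)] Fix $h$ and let $N\to\infty$. Then $S^+(O_\Phi)\to\tr(G_+\Phi)$. If $\Gamma\Phi\Gamma=\Phi$, then
\begin{equation}\label{eq:four}
N\big(S^+(O_\Phi^2)-S^+(O_\Phi)^2\big)\longrightarrow-\tr(G_+\Phi G_+\Phi)+\int\frac{|\hat\jmath(k)|^2}{h+J(k)}\frac{d^2k}{(2\pi)^2},
\end{equation}
where $j(x)=\tr(G_+\Phi G_+)(x,x)$ and $J(k)=\int\frac{k^2+4}{(p^2+1)((p+k)^2+1)}\frac{d^2p}{(2\pi)^2}$.
\end{itemize}
\end{thm}
\begin{proof}
Combine Theorems~\ref{thm:convergence} and~\ref{thm:final}.
\end{proof}

\begin{rem}
Items (B) and (C) are the Osterwalder--Schrader axioms~\cite{OS73} with a mass gap. For a Gaussian functional only the first term on the right of~\eqref{eq:four} would be present. Take $\Phi=\gamma_0\,f\otimes f'$ with scalar $f,f'$. Then $j=2(\varphi\,\partial_0\varphi'-\varphi'\partial_0\varphi)$, where $(1-\Delta)\varphi=f$ and $(1-\Delta)\varphi'=f'$. This is non-zero in general, so $S^\pm$ are not Gaussian for large $N$.
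\end{rem}

\begin{rem}
Since $J(0)=1/\pi$, the 't~Hooft coupling at zero momentum is $1/(h+1/\pi)$ to leading order. It corresponds to $2N\lambda$ in the notation of~\cite{Duc24}. The weak coupling regime of~\cite{GK85,FMRS86,DR00,Duc24} is therefore the regime of large $h$. Theorem~\ref{thm:main} covers the remaining range, including the massless endpoint.
\end{rem}

The second result holds for every number of flavors. Here $\lambda$ and $m$ are the running coupling and the running mass at unit scale, see Theorem~\ref{thm:UV}. The choice $m=0$ gives $r_\varepsilon=0$, and $\lambda$ does not depend on the volume.

\begin{thm}\label{thm:main2}
There are $L_0,\delta_0>0$ and, for every $N\geq2$, a number $\lambda_N>0$ such that the following holds for $0<\lambda\leq\lambda_N$ and $m\in(-\lambda,\lambda)$.
\begin{itemize}
\item[(A)] On every rectangular torus with sides larger than $L_0$ the limit $S_\bT=\lim_{\varepsilon\searrow0}S_{\bT,\varepsilon}$ exists and $|S_\bT(F)|\leq\|F\|$. All limit points of $S_{\bT_L}$ as $L\to\infty$ are translation invariant and reflection positive.
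\item[(B)] If the quantity $a_2(T)$ of Def.~\ref{dfn:a} is at most $\delta_0$ for one $T>L_0$, then Items (A)--(C) of Theorem~\ref{thm:main} hold.
\end{itemize}
\end{thm}
\begin{proof}
See Lemma~\ref{lem:spectrum} and Theorem~\ref{thm:convergence}.
\end{proof}

\subsection{Method of the proof}

We use no cluster or contour expansion for the infrared problem. The model is analyzed directly only on tori whose size is a power of $\log N$. There, after the high frequencies have been integrated out, the number of remaining modes is much smaller than $N$, and the model becomes an integral over a unitary group. This group is compact, so the non-polynomial effective potential is only evaluated inside its domain of convergence. Thus there is no unbounded auxiliary field to be matched with the ultraviolet expansion. We pass from these tori to the plane by exchanging the roles of space and time.

\subsection{Possible generalizations}

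Theorem~\ref{thm:main} (A)--(C) and the symmetry breaking at $h=0$ are expected for all $N\geq2$. We do not prove this, because we can verify the condition in Theorem~\ref{thm:main2}~(B) only for large $N$. The gap should tend to one as $N\to\infty$, which is much more than our bound on $\mu$. For $0<h<N^{-1/1000}$ we do not decide whether $S^+=S^-$. Unlike~\cite{Duc24}, we remove the two cutoffs one after the other.

\subsection{Overview of the literature}

The weakly coupled massive model was constructed by Gaw\k{e}dzki and Kupiainen~\cite{GK85} and by Feldman, Magnen, Rivasseau and S\'en\'eor~\cite{FMRS86}. The latter work includes the Osterwalder--Schrader axioms and Borel summability. Disertori and Rivasseau~\cite{DR00} obtained bounds uniform in $N$, and Duch~\cite{Duc24} gave a construction based on the Polchinski equation. Dimock and Yuan~\cite{DY24,Dim24} proved ultraviolet bounds for the weakly coupled massless model in a fixed finite volume.

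The closest earlier result is due to Kopper, Magnen and Rivasseau~\cite{KMR95}. For large $N$ and with an ultraviolet cutoff, they proved that there are at least two phases and that the two-point function decays exponentially. The removal of this cutoff was proposed in~\cite{DR00} and is listed in~\cite{Riv00} as the problem of constructive dimensional transmutation. Fabbri and Goller~\cite{FG26} recently proved chiral long-range order in lattice models at fixed lattice spacing, and they describe the continuum problem as open.

We borrow several tools. Sec.~\ref{sec:kernels} and~\ref{sec:fixed} follow~\cite{GK85,Les87,GMR21}, and the fixed point problem for the inverse coupling is modeled on~\cite{Duc24}. The unitary integral is the fermionic case of superbosonization~\cite{KS81,LSZ08}. The truncation of a Taylor series in a zero-free disc is Barvinok's interpolation method~\cite{Bar16}. Sec.~\ref{sec:doubling} is a two-level version of the purity doubling argument from the proof of the Haldane gap~\cite{OAI26}. Extensions of that argument to near degeneracy and to fermions are discussed by Grover~\cite{Gro26}. We prove the version that we need.

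\section{Strategy of the proof}

Until Sec.~\ref{sec:small} we use units in which the renormalization group is stopped at momentum one and the fermion mass is a small number $M$. The tori analyzed directly have sides of order $\ell/M$. We choose
\begin{equation}\label{eq:scales}
M=N^{-1/100},\qquad \Lambda=\log(1/M),\qquad \ell=(\log N)^{10}.
\end{equation}
The running 't~Hooft coupling at momentum one is then $\lambda\approx\pi/\Lambda$, which is small.

In Sec.~\ref{sec:cutoffs}--\ref{sec:fixed} we construct the effective potential at unit scale, uniformly in $N$. We show that a Hamiltonian cutoff gives the same limit as the cutoff in~\eqref{eq:model}. Hence the partition function is a trace in each of the two directions. In Sec.~\ref{sec:gap} and~\ref{sec:bos} we solve the gap equation and choose a unitary contour through its solution. In Sec.~\ref{sec:action} we show that only two small balls on this contour matter. In Sec.~\ref{sec:small} we deduce that the Gibbs state on a torus of size $\ell/M$ is concentrated on at most two energy levels. Sec.~\ref{sec:doubling} shows that this property improves when the torus is doubled, and Sec.~\ref{sec:conv} draws the conclusions.

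Constants $c,C>0$ do not depend on $N$ or on the cutoffs. From Sec.~\ref{sec:gap} on they may depend on $h_0$ and on the test functions. We write $a\lesssim b$ if $a\leq C(\log N)^Cb$, and $\Ninf$ for a quantity which is $O(N^{-K})$ for every $K$.

\section{Gross--Neveu model with cutoffs}\label{sec:cutoffs}

Write $\bar\psi_a=\phi_a^{\rm t}\Gamma$. The matrices $\Gamma\gamma_\nu$ are symmetric and $\Gamma$ is antisymmetric. Hence the model is invariant under the \emph{charge conjugation} $\phi_a\leftrightarrow\psi_a$ of each flavor separately. We call a functional \emph{symmetric} if it is invariant under these $N$ maps and under $U(N)$.

\begin{lem}\label{lem:sym}
\begin{itemize}
\item[(A)] A form $\bar\psi_aK\psi_a$ with a constant matrix $K$ is invariant under charge conjugation only if $K$ is scalar. A symmetric local quartic term without derivatives is a multiple of $(\bar\psi\psi)^2$.
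\item[(B)] For $g>0$ and real $r$ we have $\fE_{C_\varepsilon}e^{\cU(g,r)}>0$ on every torus.
\end{itemize}
\end{lem}
\begin{proof}
(A) Invariance means that the $2\times2$ matrix $\Gamma K$ is antisymmetric, so $K$ is scalar. A $U(N)$ invariant quartic term has the form $\sum_{a,b}f(\psi_a\bar\psi_a,\psi_b\bar\psi_b)$ with a symmetric bilinear form $f$. Apply the first statement to the terms with $a\neq b$.

(B) The expectation is a Gaussian average over real functions $\sigma$ of $[\det(C_\varepsilon^{-1}+\sigma+r)/\det C_\varepsilon^{-1}]^N$, where the determinants are taken on the modes $|p|<1/\varepsilon$. The operator $\Gamma(C_\varepsilon^{-1}+\sigma+r)$ is real and antisymmetric. So its determinant is non-negative, and it does not vanish identically.
\end{proof}

\begin{dfn}
On a torus with periods $(0,L)$ and $(T,s)$ the \emph{Hamiltonian cutoff} is obtained by replacing $\chi(\varepsilon p)$ with $\chi(\varepsilon p_1)$ in~\eqref{eq:model}. At equal times the covariance is the mean of its two one-sided limits. The cutoff in~\eqref{eq:model} is called \emph{covariant}.
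\end{dfn}

We recall the operator form of the model with the Hamiltonian cutoff, see~\cite{Sal99}. Let $\mathsf a,\mathsf a^*$ be the canonical fermion operators on the circle of length $L$, with one-particle Hamiltonian $\Gamma\partial_1$. The fields $\psi,\bar\psi$ correspond to $\mathsf a$ and $\mathsf a^*\gamma_0$, multiplied by $\chi(\varepsilon p_1)^{1/2}$. The interaction, in antisymmetrized order, is a bounded self-adjoint operator. Let $\sH$ be the total Hamiltonian, where the free vacuum energy is set to $-\pi N/(6L)$, and let $\sP$ be the momentum. The Dyson series gives
\begin{equation}\label{eq:trace}
\Tr e^{-T\sH+is\sP}=Z_0(\bT)^N\,\fE_{C_\varepsilon}e^{\cU},\qquad
Z_0(\bT)=e^{\frac{\pi T}{6L}}\prod_{p\in\frac{2\pi}L(\bZ+\frac12)}\big|1+e^{-T|p|+isp}\big|^2 .
\end{equation}
The Schwinger functions are the corresponding time ordered traces. For $s=0$ the function $Z_0$ is the fourth power of Weber's modular function $\mathfrak f(iT/L)$, so it is symmetric in $L$ and $T$. The chiral transformation and the spatial reflection are implemented by unitary operators commuting with $\sH$.

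Since $\|\mathsf a(f)\|=\|f\|_2$, H\"older's inequality for traces gives $|S_{\bT,\varepsilon}(F)|\leq\|F\|$ when $s=0$. Suppose that $F$ is supported in $|x_0|\leq\rho<T/2$, and subtract the ground state energy from $\sH$. Then
\begin{equation}\label{eq:hat}
S_{\bT,\varepsilon}(F)=\frac{\Tr\big(e^{-(T-2\rho)\sH+is\sP}\hat F\big)}{\Tr e^{-T\sH+is\sP}},\qquad\|\hat F\|\leq\|F\| .
\end{equation}
Here $\hat F$ is the integrated time ordered product of field operators and factors $e^{-t\sH}$ across the strip $|x_0|\leq\rho$. The observable $\Theta F$ corresponds to $\hat F^*$. If $F$ is supported in $x_0>0$, then $F\,\Theta F$ corresponds to a non-negative operator.

\section{Spaces of kernels and functionals}\label{sec:kernels}

\begin{dfn}
A \emph{potential} is a sequence $V=(V_k)_{k\geq0}$ of $U(N)$ invariant functionals
\[
V_k(\psi)=\sum_{\sigma,\alpha}\int dx\int\nu_{\sigma,\alpha}(dy_2,\dots,dy_{2k})\prod_{i=1}^{2k}\partial^{\alpha_i}\psi^{\sigma_i}(x+y_i),\qquad y_1=0,\quad|\alpha_i|\leq2 .
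\]
Here $\sigma_i$ labels the components of $\psi$ and $\bar\psi$, the $\nu_{\sigma,\alpha}$ are complex measures, and $V_0$ is a multiple of $\int dx$. We set
\[
|V_k|=\inf\frac1N\sum_{\sigma,\alpha}\int e^{\sqrt{\operatorname{diam}(y)}}\,|\nu_{\sigma,\alpha}|(dy),\qquad\|V\|_\rho=\sum_k\rho^{2k}|V_k|,
\]
where the infimum is over all representations of $V_k$. The norm $\|V\|^0_\rho$ is defined in the same way without the exponential weight. The functional $V^\bT$ on a torus is obtained by restricting $x$ to a fundamental domain. For an arbitrary functional $F$ on $\bT$ we denote by $\VERT F_\rho$ the sum of the total variations of its kernels, with weight $\rho^n$ in degree $n$. This norm is submultiplicative, and $\VERT{V^\bT}_\rho\leq N|\bT|\,\|V\|_\rho^0$.
\end{dfn}

\begin{dfn}
A covariance $C$ has \emph{determinant constant} $\gamma\geq1$ if
\[
\big|\det\big(s_{ij}\,\partial_x^{\alpha_i}\partial_y^{\alpha_j'}C^{\sigma_i\sigma_j'}(x_i-y_j)\big)_{i,j\leq n}\big|\leq\gamma^{2n}
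\]
for all $n$, all points and labels, and all $s_{ij}=\langle u_i,u_j'\rangle$ with unit vectors $u_i,u'_j$.
\end{dfn}

By Gram's inequality one can take $\gamma^2=1+C\int(1+|p|)^4|C(p)|\,dp$, with the Riemann sum on a torus. Let $L(\bT)$ be the length of the shortest period of $\bT$.

\begin{lem}\label{lem:tree}
Assume that $L(\bT)\geq1$, that $C$ and $C^\bT$ have determinant constant $\gamma$, and that $|\partial^\alpha C(x)|\leq ae^{-2\kappa\sqrt{|x|}}$ for $|\alpha|\leq4$, where $a\geq1\geq\kappa>0$. There are $n$-homogeneous maps $\fT_n,\fT_n^\bT$ on potentials, with $\fT_n$ independent of $\bT$, such that
\[
\log\fE_Ce^{V^\bT(\psi+\,\cdot\,)}=\sum_{n\geq1}(\fT^\bT_nV)^\bT(\psi)
\]
as power series in $V$. For $\rho\geq1$ there is $R=R(\rho,\gamma)$ such that, with $K=Ca\kappa^{-4}$,
\[
\|\fT_n^\bT V\|_\rho^0\leq(K\|V\|_R^0)^n,\qquad
\|\fT_n^\bT V-\fT_nV\|^0_\rho\leq e^{-\kappa\sqrt{L(\bT)/2}}(K\|V\|_R)^n .
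\]
Moreover, $\|\fT_1V\|_\rho\leq\|V\|_R$, and $\|\fT_nV\|_\rho\leq(K\|V\|_R)^n$ if $\kappa=1$. If $V$ contains no derivatives, the assumptions are needed only without derivatives.
\end{lem}
\begin{proof}
We use the tree formula for fermionic truncated expectations~\cite{Les87,GMR21}. It writes the term of order $n$ as $1/n!$ times a sum over trees on the $n$ vertices. Each tree line carries a covariance. The other contracted fields give a determinant as above, averaged over $(s_{ij})$ with a probability measure. Unfolding the periodization in the tree lines defines $\fT_n^\bT$, which has $C$ on the tree lines and $C^\bT$ in the determinant. Using $C$ in both places defines $\fT_n$.

Average the representation of $V$ over permutations of the flavors. Then the mass of a kernel with one flavor index fixed is $1/N$ times its total mass. A tree line fixes the flavor at its two ends, so integrating from the leaves to the root produces no factor $N$. Each line contributes at most $Ca\kappa^{-4}$, even with the weight $e^{\kappa\sqrt{|x|}}$. The weight $e^{\kappa\sqrt{\rm diam}}$ of the whole configuration is at most the product of the weights of the vertices and lines. There are $(n-2)!/\prod_i(d_i-1)!$ trees with degrees $d_i$. At a vertex with $l$ fields, $\sum_dl!/((l-d)!(d-1)!)=l2^{l-1}$, and each remaining field contributes at most $\rho+\gamma$. This proves all bounds except the one for the difference.

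For the difference, configurations of diameter larger than $L(\bT)/2$ are controlled by the weight. For the other configurations the entries of the two determinants differ by at most $\delta=Ca\kappa^{-4}e^{-\kappa\sqrt{L(\bT)/2}}$. Expanding in minors, two such determinants of size $l$ differ by at most $\gamma^{2l}\min(2,e^{l^2\delta}-1)\leq2l^2\delta\gamma^{2l}$. The factor $l^2$ is absorbed by enlarging $R$.
\end{proof}

From now on constant terms are dropped from potentials unless they are mentioned.

\begin{dfn}
The \emph{local part} $\fL V$ is the Taylor polynomial at zero momenta of order one for $V_1$ and of order zero for $V_2$. For $b\geq4$ the \emph{rescaling} is $(\fS V)(\psi)=V(b^{-1/2}\psi(\cdot/b))$.
\end{dfn}

By Lemma~\ref{lem:sym}, for symmetric $V$ we have $\fL V=\cU(\lambda,m)+z$. Here $z$ belongs to the finite-dimensional space of local quadratic terms with one derivative. We identify $\fL V$ with $(\lambda,m,z)$. The map $\fL$ is bounded uniformly in $N$ and commutes with $\fS$, and $\fS(\lambda,m,z)=(\lambda,bm,z)$.

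\begin{lem}\label{lem:irrelevant}
If $\fL W=0$ and $b\geq R^6$, then $\|\fS W\|_R\leq CR^2b^{-1/3}\|W\|_1$, with $C$ independent of $b$ and $R$.
\end{lem}
\begin{proof}
Rescaling multiplies a term with $2k$ fields and $d$ derivatives by $b^{2-k-d}$ and divides diameters by $b$. For $k\geq3$ the factor is at most $b^{-k/3}$. For $k\leq2$ expand the fields around the first point by Taylor's formula. The local terms cancel, and we obtain a representation with $k+d\geq3$. The cost is a factor $C(1+\operatorname{diam})^2$, which is absorbed by the gain in the weight.
\end{proof}

\section{Fixed point problem}\label{sec:fixed}

Let $C_<=\chi(p)/(i\slashed p)$ and $C_>=(1-\chi(p))/(i\slashed p)$. One renormalization group step is the map $V\mapsto\fS\sum_n\fT_nV$ with the covariance $(\chi(p)-\chi(bp))/(i\slashed p)$. This covariance has a determinant constant independent of $b$, on the plane and on all tori with $L(\bT)\geq L_0(b)$. We fix constants in the following order. First, $R$ is a large universal constant. Next, $b$ is so large that $\fA=\fS(1-\fL)\fT_1$ has norm at most $1/2$ with respect to $\|\cdot\|_R$. Finally, $L_0$ is large. The step is then holomorphic in a ball whose radius does not depend on $N$.

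On symmetric potentials we use the linear coordinates
\[
x=(\lambda,m,z)=\fL\,\fE_{C_<}V(\psi+\cdot),\qquad W=(1-\fL)V .
\]
Our covariances are odd, so they vanish at the origin and convolution with them does not change local potentials. Hence $\fL V=x+O(\|W\|_R)$.

\begin{lem}\label{lem:step}
Let $\beta=(1-1/N)\pi^{-1}\log b$ and $\varrho=|x|^3+|x|\|W\|_R+\|W\|_R^2$. One step has the form
\begin{align*}
\lambda'&=\lambda+\beta\lambda^2+O(\varrho),& m'&=bm+O(|x|^2+\varrho),\\
z'&=z+O(|\lambda|^2+\varrho),& W'&=\fA W+O(|x|^2+\varrho).
\end{align*}
\end{lem}
\begin{proof}
The covariance of the step is $C_<-C_<'$, where $C'_<=\chi(bp)/(i\slashed p)$ rescales to $C_<$. This gives the linear terms. At $W=0$ the quadratic part of $x'$ is the rescaled local part of the connected graphs with two vertices and lines $C_<$, minus the same graphs with lines $C'_<$.

Graphs with one line do not contribute, since $C_<-C_<'$ vanishes near $p=0$. Graphs with two lines and a quadratic vertex do not depend on the momentum, and they contribute only to $m'$. So the quadratic parts of $\lambda'$ and $z'$ are proportional to $\lambda^2$. Let
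\[
I=\int\frac{\chi(p)^2-\chi(bp)^2}{p^2}\frac{d^2p}{(2\pi)^2}=\frac{\log b}{2\pi}.
\]
The closed flavor loop contributes $2I$ to $\beta$, each of the two vertex corrections contributes $-I/N$, and the two box graphs cancel.
\end{proof}

\begin{thm}\label{thm:UV}
There is $\lambda_\star>0$ such that for $N\geq2$, $0<\lambda\leq\lambda_\star$ and complex $|m|<\lambda$ there is a symmetric potential $V=V(\lambda,m)$ with the following properties.
\begin{itemize}
\item[(A)] $V=\cU(\lambda,m)+\zeta_0\int\bar\psi\slashed\partial\psi+V^\flat$, where $|\zeta_0|\leq C\lambda$ and $\|V^\flat\|_R\leq C\lambda^2$. Each of the three terms is continuous in $\lambda$, holomorphic in $m$, real for real $m$, and invariant under rotations and reflections. The chiral transformation acts on each term by $m\mapsto-m$.
\item[(B)] Let $m$ be real. For each of the two cutoffs there are real $g_\varepsilon,r_\varepsilon,c_\varepsilon$, with $g_\varepsilon\log(1/\varepsilon)\to\pi N/(N-1)$ and with $r_\varepsilon=0$ if $m=0$, such that on every torus with $L(\bT)\geq L_0$
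\begin{equation}\label{eq:UV}
\lim_{\varepsilon\searrow0}e^{-c_\varepsilon|\bT|}\,\fE_{C_\varepsilon}\big(Fe^{\cU(g_\varepsilon,r_\varepsilon)}\big)=\fE_{C_<}\big(\tilde Fe^{V_\bT}\big).
\end{equation}
The right side is the same for both cutoffs. The functional $V_\bT$ is $U(N)$ invariant, and
\[
\VERT{V_\bT-V^\bT}_R\leq C\lambda N|\bT|e^{-c\sqrt{L(\bT)}} .
\]
For a monomial $F$ with test functions $f_i$, the difference $\tilde F-F$ is a finite sum of products of smeared fields, pairings of $f_i$ with $C_>f_j$, and derivatives of $V_\bT$ in the directions $C_>f_i$. Each product contains $C_>$.
\end{itemize}
\end{thm}
\begin{proof}
\emph{The first step.} Write $1/\varepsilon=\vartheta b^n$ with $\vartheta\in[1,b)$, and measure momenta in units of $b^n$. We first integrate out the covariance $(\chi(p/\vartheta)-\chi(p))/(i\slashed p)$, or $(\chi(p_1/\vartheta)-\chi(p))/(i\slashed p)$ for the Hamiltonian cutoff. Lemma~\ref{lem:tree} applies without derivatives. Only the determinant bound in the second case needs a comment.

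Subtract the symbol $-i\gamma_0\chi(p_1/\vartheta)p_0/(1+p_0^2)$. The rest is an integrable Gevrey symbol, to which Gram's inequality applies. The subtracted kernel is $\operatorname{sgn}(x_0)$ times the Gram kernel $\frac12\gamma_0e^{-|x_0|}\check\chi_\vartheta(x_1)$, where $\check\chi_\vartheta$ has symbol $\chi(p_1/\vartheta)$. It is covered by the inequality of Pedra and Salmhofer~\cite{PS08},
\[
\big|\det\big(\langle v_i,w_j\rangle1_{t_i>t'_j}\big)\big|\leq\prod_i\|v_i\|\|w_i\| .
\]
On a torus take the times in $[0,T)$. Each image $e^{-|t-t'+lT|}$ with $l\neq0$ is a product of a function of $t$ and a function of $t'$, of total size at most $e^{-(|l|-1)T}$. By Laplace's expansion, determinant constants add when covariances are added. This proves the determinant bound.

The first step therefore yields a potential with coordinates $(x_n,W_n)$ which is holomorphic in $(g,b^{-n}r)$ and equals $\cU(g,b^{-n}r)$ to first order. By the inverse function theorem we may use $(\lambda_n,m_n)$ as parameters. Then $(z_n,W_n)$ is a holomorphic function of $(\lambda_n,m_n)$ which vanishes to second order.

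\emph{The flow.} We look for $(x_j,W_j)_{0\leq j\leq n}$ such that one step leads from $j$ to $j-1$ and $(\lambda_0,m_0)=(\lambda,m)$. Let $t_j=(1/\lambda+\beta j)^{-1}$ and consider the complex unit ball of the norm
\[
\sup_j\max\big(t_j^{1/2}|\lambda_j^{-1}-t_j^{-1}|,\ t_j^{-0.9}|m_j|,\ t_j^{-0.9}|z_j|,\ t_j^{-1.75}\|W_j\|_R\big).
\]
By Lemma~\ref{lem:step}, the flow equations are equivalent to
\begin{align*}
\lambda_j^{-1}&=t_j^{-1}+\sum_{1\leq i\leq j}F^\lambda_i,& m_j&=b^{-j}m+\sum_{1\leq i\leq j}b^{i-j-1}F^m_i,\\
z_j&=z_n+\sum_{j<i\leq n}F_i^z,& W_j&=\fA^{n-j}W_n+\sum_{j<i\leq n}\fA^{i-j-1}F^W_i .
\end{align*}
On the right, $(z_n,W_n)=O(t_n^{1.8})$ is the function of $(\lambda_n,m_n)$ found above. The $F_i$ are holomorphic functions of $(x_i,W_i)$ which satisfy on the ball
\[
|F_i^\lambda|\leq Ct_i^{0.65},\qquad|F_i^z|\leq Ct_i^2,\qquad|F_i^m|+\|F_i^W\|_R\leq Ct_i^{1.8}.
\]
We have $\sum_{i\leq j}t_i^{0.65}\leq Ct_j^{-0.35}$ and $\sum_{i>j}t_i^2\leq Ct_j$. So the right side maps the unit ball holomorphically into the ball of radius $C\lambda^{0.05}$. By Cauchy's estimate it is a contraction on the ball of radius $1/2$. The fixed point satisfies $|x_j|\leq Ct_j$, and therefore $\|W_j\|_R\leq Ct_j^2$. It determines $g_\varepsilon$ and $r_\varepsilon$, and $g_\varepsilon/t_n\to1$.

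The same argument works for $n=\infty$ with $z_n,W_n$ omitted. We define $V$ as the resulting potential at $j=0$. Restricted to $j\leq n$, the infinite solution solves the finite problem up to an error of norm $Ct_n^{0.05}$. Hence, for either cutoff and each fixed $j$, the finite solutions converge to the infinite one. The iteration respects reality and the chiral transformation, and for $n=\infty$ it respects rotations and reflections. This proves (A), and it shows that $r_\varepsilon=0$ for $m=0$.

\emph{The torus.} Start from the same bare parameters and use $\fT^\bT_n$ in place of $\fT_n$. At scale $j$ the torus is $b^j\bT$. By Lemma~\ref{lem:tree}, the distance $\delta_j$ between the two flows in the norm $\|\cdot\|_R^0$ satisfies
\[
\delta_n\leq C\lambda e^{-c\sqrt{b^nL(\bT)}},\qquad\delta_j\leq C\delta_{j+1}+C\lambda e^{-c\sqrt{b^jL(\bT)}} .
\]
Hence $\delta_j\leq C\lambda e^{-c\sqrt{b^jL(\bT)}}$, uniformly in $n$. The constant produced at scale $j$ is $Nb^{2j}|\bT|$ times a number independent of $\bT$, up to an error of this size. Summing these numbers defines $c_\varepsilon$, and we include the errors in $V_\bT$.

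For fixed $j$, the final potential on the torus differs by at most $C^j\delta_j$ from the result of $j$ torus steps applied to the plane potential at scale $j$. The latter converges as $\varepsilon\searrow0$, and $C^j\delta_j\to0$ as $j\to\infty$. So the limit $V_\bT$ exists and does not depend on the cutoff. Finally, $\tilde F$ arises from Gaussian integration by parts with respect to $C_\varepsilon-C_<$, and $(C_\varepsilon-C_<)f\to C_>f$ in $C^2(\bT)$.
\end{proof}

For the rectangular torus with spatial side $L$ and temporal side $T$ we set
\[
Z(L,T)=Z_0(\bT)^N\,\fE_{C_<}e^{V_\bT}.
\]

\begin{lem}\label{lem:spectrum}
For $L,T>L_0$ we have
\begin{equation}\label{eq:spectrum}
Z(L,T)=Z(T,L)=\sum_{i\geq0}e^{-TE_i(L)},
\end{equation}
where $E_0(L)\leq E_1(L)\leq\dots\leq\infty$ are the limits of the eigenvalues of $\sH+c_\varepsilon L$. If $Z$ is positive at one point, then it is positive everywhere and Theorem~\ref{thm:main2}~(A) holds. This is the case if $\lambda\leq\lambda_N$.
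\end{lem}
\begin{proof}
The symmetry follows from the covariant cutoff. With the Hamiltonian cutoff, $Z$ is a limit of traces by~\eqref{eq:trace}. The traces at $T=L_0$ are bounded, so the $i$-th eigenvalue is at least $L_0^{-1}\log(i+1)-C_L$. Along a subsequence all eigenvalues converge in $(-\infty,\infty]$, and dominated convergence gives~\eqref{eq:spectrum}. The limits are determined by $Z(L,\cdot)$, so no subsequence is needed.

By~\eqref{eq:spectrum}, positivity propagates in each variable. Then $S_\bT$ exists by~\eqref{eq:UV}, and it inherits the bound and the reflection positivity from the Hamiltonian cutoff. For fixed $N$ and $\bT$ we have $\fE_{C_<}e^{V_\bT}\to1$ as $\lambda\to0$.
\end{proof}

\section{Gap equation}\label{sec:gap}

In Sec.~\ref{sec:gap}--\ref{sec:small} the number $N$ is large, the scales are given by~\eqref{eq:scales}, and $m=h\lambda M$.

\begin{lem}\label{lem:bilocal}
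A $U(N)$ invariant functional $F$ of degree $2k\leq2N$ can be written as $f(Q,\dots,Q)$ with a symmetric $k$-linear form $f$. The total variation of the kernel of $f$, with or without weight, is at most $e^k$ times that of $F$. If $F$ is symmetric, then $f$ is invariant under charge conjugation in each argument.
\end{lem}
\begin{proof}
Existence is the first fundamental theorem of invariant theory for $U(N)$. The part of $F$ with $k$ distinct flavors is $N^{-k}\sum f(\psi_{a_1}\bar\psi_{a_1},\dots,\psi_{a_k}\bar\psi_{a_k})$. The sum has $N(N-1)\cdots(N-k+1)\geq(N/e)^k$ terms. Reading off $f$ from this part gives the other claims.
\end{proof}

Accordingly, we write $\sum_{k\leq N}V_k=Nv(Q)$, where
\[
v(Q)=\int\Big(\frac\lambda2q^2+mq\Big)dx-\zeta_0\tr(\slashed\partial Q)+v^\flat(Q),\qquad q(x)=\tr Q(x,x).
\]
The kernel of degree $k$ of $v^\flat$ has weighted mass at most $C\lambda^2(e/R^2)^k$. By Cauchy's estimate, its derivative in $m$ has mass at most $C\lambda(e/R^2)^k$. As $R$ is large, sums over $k$ converge geometrically whenever $Q$ and its derivatives are bounded by a universal constant.

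For a translation invariant kernel $G$ on the plane we define the multiplier $\Sigma_m[G]$ by $v'(G)Y=\tr(\Sigma_m[G]Y)$. The chiral transformation acts by $Q\mapsto\Gamma Q\Gamma$. Hence
\begin{equation}\label{eq:chiral}
\Sigma_m[\Gamma G\Gamma]=\Gamma\,\Sigma_{-m}[G]\,\Gamma .
\end{equation}
Note that $\Gamma(a+i\slashed p)\Gamma=-a+i\slashed p$ for scalar $a$.

\begin{lem}\label{lem:gap}
There are $\lambda$ with $1/\lambda=\Lambda/\pi+O(1)$ and real radial functions $M(p),\zeta(p)$ on the unit disc with
\[
|M(p)-M|+|\nabla M(p)|\leq C\lambda M,\qquad|\zeta(p)|\leq C\lambda,
\]
such that $\Sigma=M(p)+i\zeta(p)\slashed p$ and $G=\chi\,(i\slashed p+\chi\Sigma)^{-1}$ satisfy $\Sigma=\Sigma_m[G]$. Moreover,
\begin{equation}\label{eq:decay}
|\partial^\alpha G(x)|\leq CM^{-1}e^{-c\sqrt{M|x|}},\qquad|\alpha|\leq4 .
\end{equation}
\end{lem}
\begin{proof}
Let $\lambda\in[\pi/(2\Lambda),2\pi/\Lambda]$, $\omega=(p^2+M^2)^{1/2}$ and $M(p)=M(1+a(p))$. Take complex radial $a,\zeta$ with supremum norms at most $1/4$. On the unit disc,
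\[
\mathcal D:=\det(i\slashed p+\chi\Sigma)=p^2(1+\chi\zeta)^2+\chi^2M(p)^2
\]
is comparable with $\omega^2$ in modulus. So $\|G\|_{L^1(dp)}\leq C$, and the scalar part $G_{\rm s}=M(p)\chi^2/\mathcal D$ of $G$ satisfies $\|G_{\rm s}\|_{L^1}\leq CM\Lambda$.

We first solve $Ma+i\zeta\slashed p=-i\zeta_0\slashed p+(v^\flat)'(G)$. By invariance under rotations and reflections, the right side is a radial scalar plus a radial multiple of $i\slashed p$. Its $C^1$ norm is at most $C\lambda$. By~\eqref{eq:chiral} its scalar part vanishes when $G_{\rm s}=0$ and $m=0$. So the scalar part has $C^1$ norm at most $C\lambda^2M\Lambda+C\lambda m\leq C\lambda M$. The resulting holomorphic map of $(a,\zeta)$ takes values in the ball of radius $C\lambda$, and hence it is a contraction on the ball of radius $1/8$. Its fixed point is real and continuous in $\lambda$.

It remains to arrange that $M=m+\lambda\tr G(x=0)$, that is,
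\[
\frac1\lambda=h+\frac2M\int G_{\rm s}\frac{d^2p}{(2\pi)^2}.
\]
The right side is $\Lambda/\pi+O(1)$, so the intermediate value theorem gives a solution.

Because of the weight in our norms, $|\partial^\alpha\Sigma|\leq C^{|\alpha|+1}(\alpha!)^2$. Also, $|(i\slashed p+\chi\Sigma)^{-1}|\leq C/M$. Differentiating the inverse gives
\begin{equation}\label{eq:gevrey}
|\partial_p^\alpha(i\slashed p+\chi\Sigma)^{-1}|\leq(C/M)^{|\alpha|+1}(\alpha!)^2 .
\end{equation}
Integration by parts yields~\eqref{eq:decay}.
\end{proof}

We fix these $\lambda$, $\Sigma$, $G$ and set $s=\chi\mathcal D^{-1/2}$. Then
\begin{equation}\label{eq:G}
G^*G=s^2,\quad G_{\rm s}=M(p)s^2,\quad s\leq\frac{1+C\lambda}\omega,\quad|\nabla G|\leq\frac C{\omega^2},\quad MG(Mp)\to G_+(p).
\end{equation}
The convergence, as $N\to\infty$, is uniform on $\bR^2$.

\section{Bosonization}\label{sec:bos}

In Sec.~\ref{sec:bos}--\ref{sec:small} the torus is rectangular, with sides in $[\ell/M,16\ell/M]$. We write $\av f=|\bT|^{-1}\sum_pf(p)$ and
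\[
\Pi=2\av{s^2}=1/\lambda+O(1).
\]
The spinors with momenta $|p|<1$ form a space of dimension $D\lesssim M^{-2}$, so that $D^2\lesssim N^{1/25}$. Under $\fE_{C_<}$ the field $Q$ is a $D\times D$ matrix, and $G^{-1}=C_<^{-1}+\Sigma$ on this space. We factor $G=AB$ with $A=s^{1/2}$ and $B=s^{-1/2}G$. For matrices, $\|X\|$ is the Hilbert--Schmidt norm and $\langle X,X'\rangle=\tr(X^*X')$. The normalized Haar measure on $U(D)$ is $dU$.

\begin{lem}\label{lem:bos}
For every entire function $f$ of a $D\times D$ matrix,
\[
\fE_Gf(Q)=\frac{\int f(AUB)\,e^{N\tr U}\det U^{-N}dU}{\int e^{N\tr U}\det U^{-N}dU}.
\]
\end{lem}
\begin{proof}
A linear change of variables reduces the claim to $A=B=1$. The weight of $\fE_G$ is then $e^{N\tr Q}$. Replacing $f$ by $f(U\,\cdot)$ multiplies the Berezin integral of $f(Q)$ by $\det U^N$. Hence $f$ may be replaced by its average $\int f(U\,\cdot)\det U^{-N}dU$. This average equals $\det(\cdot)^N\int f(U)\det U^{-N}dU$, first on $U(D)$ and then everywhere by analyticity. So the Berezin integral of $f(Q)$ is a fixed non-zero multiple of $\int f(U)\det U^{-N}dU$.
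\end{proof}

\begin{lem}\label{lem:symbol}
There is a universal $R_0$ such that every $U(N)$ invariant functional $F$ on $\bT$, restricted to the modes $|p|<1$, equals $f(Q)$ for a polynomial $f$ with $|f(AUB)|\leq\VERT F_{R_0}$ whenever $\|U\|_{\rm op}\leq2$.
\end{lem}
\begin{proof}
Let $F$ have degree $2k$. Since $\av s\leq C$, the kernel of $AUB$ and its derivatives are bounded by $C\|U\|_{\rm op}$. So for $k\leq N$ the claim follows from Lemma~\ref{lem:bilocal}.

Let $k>N$. By invariant theory, $F=f(Q)$ with $f$ homogeneous of degree $k$. Decompose $f(AUB)=\sum_\tau f_\tau(U)$ into isotypic components under $U(D)\times U(D)$, indexed by Young diagrams $\tau$ with $k$ boxes. A component with a row longer than $N$ antisymmetrizes more than $N$ flavor indices. It does not contribute to $F$, and we drop it. By Wick's rule, the Gaussian expectation of $F$ with covariance $AUB$ is
\[
N^{-k}\sum_\tau c_\tau f_\tau(U),\qquad c_\tau=\prod_{(i,j)\in\tau}(N+i-j).
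\]
Indeed, $c_\tau$ is the eigenvalue of $\sum_\pi\operatorname{sgn}(\pi)N^{{\rm cycles}(\pi)}\pi$ in the representation $\tau$ of the symmetric group~\cite{Juc74}. Estimating row by row gives $c_\tau\geq(N/e)^k$.

By Gram's inequality the expectation is at most $C^k\VERT F_1$ for unitary $U$. The $f_\tau$ are orthogonal in $L^2(U(D))$, so $\|\sum f_\tau\|_{L^2}\leq(eC)^k\VERT F_1$. The homogeneous polynomials of degree $k$ form a translation invariant space of functions on $U(D)$ of dimension at most $2^{D^2+k}\leq4^k$. On such a space the supremum norm is at most $2^k$ times the $L^2$ norm. The maximum principle and homogeneity extend the bound to $\|U\|_{\rm op}\leq2$.
\end{proof}

We may assume that $R\geq2R_0$. Set
\[
X=U-1,\qquad w(X)=v(AUB)-\tr(\Sigma AUB),
\]
where $v$ is now evaluated on the torus. By Theorem~\ref{thm:UV} and Lemma~\ref{lem:symbol}, the functional $V_\bT-Nv(Q)$ is represented by a polynomial $\epsilon(U)$ which is $\Ninf$ for $\|U\|_{\rm op}\leq2$. If $\tilde F$ is represented by $f(U)$, then Lemma~\ref{lem:bos} gives
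\begin{equation}\label{eq:rep}
\fE_{C_<}\big(\tilde Fe^{V_\bT}\big)=\det(C_<G^{-1})^N\,\frac{\int f(U)\,e^{N(\tr X+w(X))+\epsilon(U)}\det U^{-N}dU}{\int e^{N\tr X}\det U^{-N}dU}.
\end{equation}
By~\eqref{eq:decay}, $G^\bT-G$ and its derivatives are $\Ninf$ at distances up to $L(\bT)/2$. Larger distances are suppressed by the weight. Hence $v'(G)$ and $v'(\Gamma G\Gamma)$ take the same values on the torus and on the plane, up to $\Ninf$. In particular,
\begin{equation}\label{eq:grad}
\|w'(0)\|=\Ninf .
\end{equation}

The chiral transformation acts by $U\mapsto\Gamma U\,B\Gamma B^{-1}$. This is an isometry of $U(D)$ which preserves $dU$, $\det U$ and $\tr(C_<^{-1}AUB)$. It maps $1$ to $1+X_-$, where
\[
X_-=A^{-1}(\Gamma G\Gamma-G)B^{-1}=-2M(p)G^* .
\]
We have $\|X_-\|_{\rm op}\geq1$, and $\|X_-\|^2$ is comparable with $\ell^2/\lambda$.

\section{Bounds for the action}\label{sec:action}

For unitary $U$ we have $\re\tr X=-\|X\|^2/2$. We must show that this dominates $\re(w(X)-w(0))$ away from $0$ and $X_-$. The two terms cancel to leading order, which is the main difficulty.

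Let $Y=AXB$ and $q_X(x)=\tr Y(x,x)$. We denote by $\|Y\|_n$ the supremum of the $L^n(\bT)$ norms of the functions $x\mapsto\partial_1^\alpha\partial_2^{\alpha'}Y(x+y,x+y')$, over all $y,y'$ and $|\alpha|,|\alpha'|\leq2$. We decompose $X=\sum_kX_k$ according to the momentum transfer, so that $X_k$ has the $2\times2$ blocks $X_k(p)=X(p+k,p)$. Let $X_{\rm hi}$ be the sum over $|k|>2M^{1/2}$, and let $X_{\rm lo}=X-X_{\rm hi}$. Finally, $\cB=w''(0)$ is a symmetric bilinear form which couples $X_k$ only to $X_{-k}$.

\begin{lem}\label{lem:basic}
\begin{itemize}
\item[(A)] $\|Y\|_\infty\leq C\|X\|_{\rm op}$, $\ \|Y\|_2^2\leq C\lambda^{-1}\|X\|^2$ and $\|q_X\|_2^2\leq\Pi\|X\|^2$.
\item[(B)] Let $\theta\in(0,1)$. If $X(p,p')=0$ whenever $|p|,|p'|\leq M^\theta$, then $\lambda\|q_X\|_2^2\leq(\theta+C\lambda)\|X\|^2$.
\item[(C)] If $\|X\|_{\rm op}\leq3$, then $|w(X)-w(0)-w'(0)X-\frac12\cB(X,X)|\leq C\lambda^2\|Y\|_3^3\leq C\lambda\|X\|^2$.
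\item[(D)] There is a real $\lambda_*=\lambda+O(\lambda^2)$ such that the form $\cB_0(X,X')=\lambda_*\int q_Xq_{X'}$ satisfies $\|\cB-\cB_0\|_{\rm op}\leq C\lambda^{3/2}$.
\end{itemize}
\end{lem}
\begin{proof}
The first bound in (A) was noted above. By Parseval and Cauchy--Schwarz,
\[
\|q_X\|_2^2=|\bT|^{-1}\sum_k\Big|\sum_p\tr Y_k(p)\Big|^2\leq\sum_k2\av{s(p)s(p+k)}\|X_k\|^2 .
\]
The same argument applies to $\|Y\|_2$. This proves (A).

In (B) one of the two momenta exceeds $P=M^\theta$. The terms in which both exceed $P/2$ contribute at most $2\av{1_{|p|>P/2}\,s^2}\leq\theta\Lambda/\pi+C$. The other terms contribute at most $CP^{-1}\av{1_{|p|\leq P}\,\omega^{-1}}\leq C$.

In (C) only $v^\flat$ contributes. We apply H\"older's inequality to three factors $Y$ and bound the other factors in the supremum norm.

For (D) write
\begin{equation}\label{eq:K}
\cB(X,X')=|\bT|^{-1}\sum_{k,p,p'}K(k,p,p')\big(Y_k(p),Y'_{-k}(p')\big),
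\end{equation}
where $K$ takes values in bilinear forms on $2\times2$ matrices. The function $K-\lambda\tr\otimes\tr$ and its gradient are $O(\lambda^2)$. By Lemmas~\ref{lem:bilocal} and~\ref{lem:sym}~(A), $K(0,0,0)=\lambda_*\tr\otimes\tr$. The difference $K-K(0,0,0)$ is at most $C\lambda^2(|p|+|p+k|+|p'|+|p'-k|)$. Since $\av{(|p|+|p+k|)^2s(p)s(p+k)}\leq C$, Cauchy--Schwarz bounds its contribution by $C\lambda^2\Pi^{1/2}\|X\|\|X'\|$.
\end{proof}

Let $\mathbf e=X_-/\|X_-\|$ and $\tilde\Pi(k)=\av{\tr G(p)G(p+k)}\in\bR$.

\begin{lem}\label{lem:hessian}
\begin{itemize}
\item[(A)] $\cB(\mathbf e,X)=(1-h\lambda)\langle\mathbf e,X\rangle+O(h\lambda^2+M)\|X\|$, and $\lambda_*\Pi=1-h\lambda+O(\lambda^{3/2})$.
\item[(B)] $|\tilde\Pi(k)|\leq\Pi-c$ for all $k$, and $|\cB(H,H)|\leq(1-c\lambda)\|H\|^2$ for Hermitian $H$.
\item[(C)] For all $X$,
\[
\|X\|^2-\re\cB(X,X)\geq\Big(\frac{h\lambda}2-CM^{1/2}\Big)\|X\|^2+\frac{c\lambda}{\ell^2}\dist(X,\bR X_-)^2+\frac14\|X_{\rm hi}\|^2 .
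\]
\end{itemize}
\end{lem}
\begin{proof}
(A) By~\eqref{eq:chiral},
\[
\Sigma_m[\Gamma G\Gamma]-\Sigma=-2M(p)+2m+O(\lambda m)=-2(1-h\lambda)M(p)+O(h\lambda^2M).
\]
Since $\langle X_-,X\rangle=-2\tr(M(p)AXB)$, it follows that
\[
w'(X_-)X=(1-h\lambda)\langle X_-,X\rangle+O(h\lambda^2+M)\|X_-\|\|X\| .
\]
On the other hand, $Y_-=AX_-B=-2G_{\rm s}$ satisfies $\|Y_-\|_\infty\leq CM/\lambda$. Hence
\[
|w'(X_-)X-w'(0)X-\cB(X_-,X)|\leq C\lambda^2\|Y_-\|_\infty\|Y_-\|_2\|Y\|_2\leq CM\|X_-\|\|X\| .
\]
This proves the first claim. In the sector $k=0$ we have $\cB_0(X,X')=\lambda_*\Pi\langle\mathbf e_0,X\rangle\langle\mathbf e_0,X'\rangle$, where $\mathbf e_0=-G^*/\|G\|=\mathbf e+O(\lambda)$. The product $\langle\mathbf e_0,\mathbf e\rangle$ is real, so it equals $1-O(\lambda^2)$. Taking $X=\mathbf e$ gives the second claim.

(B) We have $\Pi\pm\tilde\Pi(k)=\frac12\av{\|G(p)^*\pm G(p+k)\|^2}$. Restrict the sum to $|p|\leq M$ and use~\eqref{eq:G}. The integral $\int_{|p|\leq1}\|G_+(p)^*\pm G_+(p+k)\|^2dp$ is continuous and positive in $k$, and it has a positive limit at infinity. This proves the first claim.

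For a function $\sigma$ with $\|\sigma\|_2=1$ let $Z=B\sigma A$, so that $\int\sigma q_H=\tr(ZH)$. Then $\|Z\|^2\leq\Pi$ and $|\tr Z^2|\leq\sup|\tilde\Pi|$. The Hermitian part of $Z$ has squared norm $\frac12(\|Z\|^2+\re\tr Z^2)\leq\Pi-c/2$. Therefore $\|q_H\|_2^2\leq(\Pi-c/2)\|H\|^2$. Now use (A) and Lemma~\ref{lem:basic}~(D).

(C) We treat the sectors separately. For $|k|>2M^{1/2}$ the norm of $\cB$ is at most $1/2+o(1)$, by Lemma~\ref{lem:basic}~(B),~(D).

In the sector $k=0$ let $X^\perp$ be the component of $X$ orthogonal to $\mathbf e$. By (A) and the form of $\cB_0$,
\begin{equation}\label{eq:zero}
\big|\cB(X,X')-(1-h\lambda)\langle\mathbf e,X\rangle\langle\mathbf e,X'\rangle\big|\leq\tfrac14\|X^\perp\|\|X'^\perp\|+C(h\lambda^2+M)\|X\|\|X'\| .
\end{equation}
Writing $X=(a+ia')\mathbf e+X^\perp$ with real $a,a'$, we obtain (C) in this sector.

Let $0<|k|\leq2M^{1/2}$ and $\|X_k\|=\|X_{-k}\|=1$. We move $X_k$ into the sector $k=0$. Put $\alpha(p)=s(p)^2/(s(p)^2+s(p+k)^2)$ and define $\tilde X_k=A^{-1}\tilde Y_kB^{-1}$ by
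\[
\tilde Y_k(p)=\alpha(p)Y_k(p)+(1-\alpha(p-k))Y_k(p-k).
\]
Then
\[
\|\tilde X_k\|^2\leq\sum_p\frac{2\|Y_k(p)\|^2}{s(p)^2+s(p+k)^2}\leq\sum_p\frac{\|Y_k(p)\|^2}{s(p)s(p+k)}=1 .
\]
The kernel in~\eqref{eq:K} is Lipschitz, so $\cB(X_k,X_{-k})=\cB(\tilde X_k,\tilde X_{-k})+O(M^{1/2})$.

Let $u(p)=M(p)s(p)$. We have $M(p+k)=M(p)(1+O(|k|))$. So Cauchy--Schwarz, applied to $\sum_pM(p)\tr\tilde Y_k(p)$, gives
\[
|\langle\mathbf e,\tilde X_k\rangle|^2\leq\frac{\av{u(p)u(p+k)}}{\av{u^2}}+CM^{1/2}=1-\frac{\av{(u(p)-u(p+k))^2}}{2\av{u^2}}+CM^{1/2}.
\]
Since $|k|\geq cM/\ell$, there is an integer $n\leq C\ell$ with $|nk|\geq10M$. For $|p|\leq M$ we have $u(p)-u(p+nk)\geq1/2$. By the triangle inequality, $\av{(u(p)-u(p+k))^2}\geq cM^2/n^2$. Since $\av{u^2}\leq CM^2/\lambda$, the mean $\eta$ of the two numbers $|\langle\mathbf e,\tilde X_{\pm k}\rangle|^2$ is at most $1-c\lambda\ell^{-2}$. Now~\eqref{eq:zero} gives
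\[
|\cB(X_k,X_{-k})|\leq(1-h\lambda)\eta+\tfrac14(1-\eta)+C(h\lambda^2+M^{1/2})\leq1-\frac{h\lambda}2-\frac{c\lambda}{\ell^2}.
\]
This finishes the proof.
\end{proof}

\begin{thm}\label{thm:wells}
Let $U$ be unitary with $\re(\tr X+w(X)-w(0))\geq-M^{1/9}$. Then either $\|X\|\leq\frac12M^{1/20}$, or else $\|X-X_-\|\leq\frac12M^{1/20}$ and $h<M^{1/10}$.
\end{thm}
\begin{proof}
Suppose first that $\|X\|\geq M^{-1/10}$. The block of $X$ with both momenta at most $M^{19/20}$ has operator norm at most $2$ and rank $\lesssim M^{-1/10}$. So its Hilbert--Schmidt norm is $o(\|X\|)$. By Lemma~\ref{lem:basic}~(A),~(B), $\lambda\|q_X\|_2^2\leq(19/20+o(1))\|X\|^2$. By Items~(C),~(D) of that lemma, the real part in the statement is then at most $-\|X\|^2/100$. This is a contradiction.

Hence $\|X\|\leq M^{-1/10}$. Only $O(M|\bT|)$ values of $k$ occur in $X_{\rm lo}$, so $\|Y_{\rm lo}\|_\infty\leq CM^{1/2}\|Y_{\rm lo}\|_2\leq1$. Consequently, $\|Y_{\rm hi}\|_\infty\leq C$ and
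\[
\lambda^2\|Y\|_3^3\leq CM^{1/5}+C\lambda\|X_{\rm hi}\|^2 .
\]
Lemmas~\ref{lem:basic}~(C) and~\ref{lem:hessian}~(C) now give
\begin{equation}\label{eq:close}
h\lambda\|X\|^2+\lambda\ell^{-2}\dist(X,\bR X_-)^2\leq CM^{1/9}.
\end{equation}
Thus $X=tX_-+Z$ with real $t$ and $\|Z\|\lesssim M^{1/18}$. Since $1+X_-$ is unitary,
\[
(1+tX_-)^*(1+tX_-)-1=t(t-1)X_-^*X_- .
\]
Since $1+X$ is unitary as well, we get $|t(t-1)|\leq3\|Z\|$. Therefore $\min(\|X\|,\|X-X_-\|)\lesssim M^{1/18}$. If $X$ is close to $X_-$, then~\eqref{eq:close} gives $h\leq CM^{1/9}$.
\end{proof}

\section{Partition function on small tori}\label{sec:small}

The integrand in~\eqref{eq:rep} is complex and the dimension $d=D^2$ grows with $N$. We therefore need the following form of Laplace's method.

\begin{lem}\label{lem:laplace}
Let $\varphi$ be holomorphic on the ball $\|H\|\leq1/2$ in $\mathbb C^d$, where $d\lesssim N^{1/25}$. Assume that $|\varphi-\varphi(0)|\leq C$, that $\|\varphi'(0)\|\lesssim M^{1/10}$, and that $-\re\varphi''(0)\geq c\lambda$ on $\bR^d$. Then $\varphi$ has a critical point $H_*$, depending continuously on $\varphi$, with $\|H_*\|\lesssim\|\varphi'(0)\|$. Let $\sG=-\varphi''(H_*)$. For holomorphic $f$ with $|f|\leq C$ on the ball,
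\begin{multline*}
\int_{H\in\bR^d,\ \|H\|\leq M^{1/20}}fe^{N\varphi}\,dH\\
=\frac{e^{N\varphi(H_*)}}{\det(N\sG/2\pi)^{1/2}}\Big(\mathbb E\big[(1+\theta(\xi))f(H_*+\mathsf R\xi)\,1_{\|\xi\|\leq N^{1/20}}\big]+\Ninf\Big).
\end{multline*}
Here $\xi$ is a standard real Gaussian vector, $\mathsf R\mathsf R^{\rm t}=(N\sG)^{-1}$ and $\|\mathsf R\|_{\rm op}\lesssim N^{-1/2}$. The function $\theta$ does not depend on $f$, and $|\theta|\leq N^{-1/4}$. The logarithm of the determinant is $O(d\log N)$.
\end{lem}
\begin{proof}
The inverse of $\varphi''(0)$ has norm $O(1/\lambda)$, and $\varphi'''$ is bounded near zero. So the contraction principle gives $H_*$. Write $\sG=P^{\rm t}(1+i\Omega)P$ with $P$ real and $\Omega$ real diagonal. The operator norms of $P^{\pm1}$ and $\Omega$ are $\lesssim1$. Consider the chains
\[
H_t(\kappa)=tH_*+P^{-1}(1+i\Omega)^{-t/2}\kappa,\qquad\kappa\in\bR^d,\quad\|\kappa\|\leq M^{1/15},\quad t\in[0,1].
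\]
We have $\re(1+i\Omega)^{1-t}\geq1$, by the concavity of $\log\cos$. By Taylor's formula, $N\re(\varphi-\varphi(H_*))\leq-N^{1/2}$ on the boundaries of these chains. The same holds on the part of the domain of integration outside the chain $H_0$. All volumes and Jacobians are at most $e^{Cd\log N}$. By Stokes' theorem we may therefore integrate over $H_1$, with a negligible error.

On that chain $\varphi-\varphi(H_*)=-\|\kappa\|^2/2$, up to an error $\lesssim\|\kappa\|^3$. Substitute $\kappa=N^{-1/2}\xi$. The region $\|\xi\|>N^{1/20}$ contributes at most $C^de^{-N^{1/10}/8}$. In the remaining region $N\|\kappa\|^3\leq N^{-7/20}$.
\end{proof}

In the next theorem the observables $O_\Phi$ are taken in physical units. This means that $\Phi(x,y)$ is replaced by $M^3\Phi(Mx,My)$. We call $\Phi$ \emph{even} if $\Gamma\Phi\Gamma=\Phi$, and \emph{odd} if $\Gamma\Phi\Gamma=-\Phi$.

\begin{thm}\label{thm:small}
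The following holds uniformly for $L,T\in[\ell/M,16\ell/M]$.
\begin{itemize}
\item[(A)] There are real $F_\pm(L)$ such that, uniformly in $h\in[0,h_0]$,
\[
Z(L,T)=\big(e^{TF_+(L)}+e^{TF_-(L)}\big)\big(1+\Ninf\big).
\]
If $h=0$, then $F_+=F_-$. If $h\geq M^{1/10}$, the second term is absent.
\item[(B)] Fix $h$, and assume that $\Phi$ is even if $h=0$. Then Theorem~\ref{thm:main}~(E) holds with $S_\bT$ in place of $S^+$.
\item[(C)] If $h=0$ and $\Phi,\Phi'$ are odd, then $S_\bT((O_\Phi)_xO_{\Phi'})\to\tr(G_+\Phi)\tr(G_+\Phi')$, uniformly in $x$.
\end{itemize}
\end{thm}
\begin{proof}
\emph{The two wells.} Let $w_+=w$. If $h<M^{1/10}$, define $w_-$ like $w$, with the same $G$ and $\Sigma$ but with $V(\lambda,-m)$ in place of $V(\lambda,m)$. On the set $\|X\|_{\rm op}\leq3$ the first two derivatives of $w_--w_+$ are $\lesssim h$. Define
\[
I_\pm(z)=\int_{\{U=e^{iH}:\ \|H\|\leq M^{1/20}\}}e^{N(\tr X+zw_\pm(X))}\det U^{-N}dU .
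\]
The chiral transformation turns the integral over the image of this ball into $I_-(1)$.

In the variable $H$, the Haar density is a constant $e^{O(d\log N)}$ times a function $\mathcal J$ which is holomorphic with $|\log\mathcal J|\leq CD\|H\|^2$ for $\|H\|\leq1/2$. Set
\[
\varphi_z(H)=\tr(e^{iH}-1-iH)+zw_\pm(e^{iH}-1)+N^{-1}\log\mathcal J(H).
\]
By~\eqref{eq:grad} and Lemma~\ref{lem:hessian}~(B), Lemma~\ref{lem:laplace} applies to $\varphi_z$ for all complex $|z|\leq1+c\lambda$. Hence $I_\pm$ has no zeros in this disc. Moreover, $g_\pm(z)=\log(I_\pm(z)/I_\pm(0))$ is holomorphic there and bounded by $N^2$.

Lemma~\ref{lem:laplace} also gives $|I_+(1)|\geq|e^{Nw(0)}|e^{-Cd\log N}$. By Theorem~\ref{thm:wells}, the part of the integral in~\eqref{eq:rep} outside the one or two balls is negligible. By Lemma~\ref{lem:laplace} again, $\epsilon(U)$ changes the integral over each ball by a factor $1+\Ninf$.

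\emph{Extensivity.} Let $|z|\leq1/4$. By Lemma~\ref{lem:basic}, outside the ball around $U=1$ we have $\re(\tr X+z(w_\pm(X)-w_\pm(0)))\leq-\|X\|^2/8$. So Lemma~\ref{lem:bos} gives
\begin{equation}\label{eq:smallz}
g_\pm(z)=\log\fE_Ge^{z\hat V_\pm^\bT}+O(e^{-\sqrt N}),\qquad\hat V_\pm=\sum_{k\leq N}V_k(\lambda,\pm m)+\int\bar\psi\Sigma\psi .
\end{equation}
The potentials $\hat V_\pm$ are real, bounded in norm and independent of $\bT$. By~\eqref{eq:decay} we can apply Lemma~\ref{lem:tree} with $a=C/M$ and $\kappa=cM^{1/2}$. It shows that the $n$-th Taylor coefficient of $g_\pm$ equals
\[
|\bT|f_{\pm,n}+O\big(N^{n+2}e^{-c\sqrt\ell}+4^ne^{-\sqrt N}\big),
\]
with real $f_{\pm,n}$ independent of $\bT$. We use this for $n\leq(\log N)^3$, where the errors sum to $\Ninf$. By Cauchy's estimate, the other coefficients sum to at most $CN^2\lambda^{-1}(1+c\lambda)^{-(\log N)^3}=\Ninf$. Hence $g_\pm(1)=f_\pm LT+\Ninf$, with real $f_\pm$ independent of the torus.

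\emph{The free factor.} We have $\det(C_<G^{-1})=\prod_p\mathcal D(p)/p^2$, where $\mathcal D=p^2$ for $|p|\geq1$. Let $\nu(p_1)=(p_1^2+M^2\chi(p_1))^{1/2}$. The function $\log(\mathcal D/(p_0^2+\nu^2))$ is supported in $|p_1|\leq1$. Its derivatives obey the bound~\eqref{eq:gevrey} with an extra factor $(1+p_0^2)^{-1}$. By Poisson summation, its sum over $p$ is a constant multiple of $LT$, up to $\Ninf$. Furthermore,
\[
\prod_{p_0}\frac{p_0^2+\nu^2}{p_0^2+p_1^2}=\frac{\cosh^2(T\nu/2)}{\cosh^2(Tp_1/2)} .
\]
Comparing with~\eqref{eq:trace}, we find a real $F_0(L)$ such that
\[
Z_0(\bT)\det(C_<G^{-1})=e^{TF_0(L)+\Ninf}\prod_{p_1}(1+e^{-T\nu})^2=e^{TF_0(L)+\Ninf}.
\]
Together with~\eqref{eq:rep} this proves (A).

\emph{Observables.} The test functions vary on the scale $1/M$, and $C_>$ vanishes for $|p|\leq1/2$. Hence $\|C_>f\|_{C^2}=\Ninf$. If $F$ is a product of one or two observables $O_\Phi$, it follows that $\VERT{\tilde F-F}_{R_0}=\Ninf$. By Lemmas~\ref{lem:symbol} and~\ref{lem:laplace} we may ignore $\tilde F-F$.

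The observable $O_\Phi$ is represented by $\tr(Uo)$, where $o=B\Phi A$ has bounded trace norm. By~\eqref{eq:G}, $\tr o\to\tr(G_+\Phi)$ and $\tr o^2\to\tr(G_+\Phi G_+\Phi)$. For $h=0$ the two wells have equal weights, and in the second well $\Phi$ is replaced by $\Gamma\Phi\Gamma$. So it suffices to consider the first well, where $H_*=\Ninf$. This proves (C) and the first limit in (B).

We have $\tr(Xo)=i\tr(Ho)+O(\|H\|^2)$ and $\|\mathsf R\xi\|\lesssim N^{-9/20}$. By Lemma~\ref{lem:laplace}, the mean of $\tr(Xo)$ is $\lesssim N^{-7/10}$, and $N$ times its second moment differs from $-\tr(o\,\sG^{-1}o)$ by a term $\lesssim N^{-3/20}$. Here we identify forms with operators through the pairing $\tr(XX')$. Then $\sG=\sG_0+O(\lambda^{3/2})$ with $\sG_0=1+\lambda_*q^{\rm t}q$, where $q$ is the map $X\mapsto q_X$. The operator $qq^{\rm t}$ is the multiplier $\tilde\Pi$. Hence
\[
\sG_0^{-1}=1-q^{\rm t}(\lambda_*^{-1}+\tilde\Pi)^{-1}q,\qquad\lambda_*^{-1}+\tilde\Pi=h+\Pi+\tilde\Pi+O(\lambda^{1/2})\geq c,
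\]
by Lemma~\ref{lem:hessian}. The function $q_o(x)=\tr(G\Phi G)(x,x)$ is bounded in $L^2$, so $\|\sG_0^{-1}o\|\leq C\lambda^{-1/2}$. Since $\|\sG^{-1}\|_{\rm op}\leq C/\lambda$, the resolvent identity shows that replacing $\sG$ by $\sG_0$ costs $O(\lambda^{1/2})$. Finally, by~\eqref{eq:G} and dominated convergence,
\[
\Pi+\tilde\Pi(Mk)\to\frac12\int\|G_+(p)^*+G_+(p+k)\|^2\frac{d^2p}{(2\pi)^2}=J(k).
\]
The rescaled Fourier coefficients of $q_o$ converge to $\hat\jmath$ and decay rapidly, uniformly in $N$. This gives~\eqref{eq:four}.
\end{proof}

\section{Doubling of the torus}\label{sec:doubling}

In this section we only use that $Z$ is positive and satisfies~\eqref{eq:spectrum}. All constants are universal.

\begin{dfn}\label{dfn:a}
Let $\pi_i=e^{-TE_i(L)}/Z(L,T)$ be the Gibbs weights. For $r\in\{1,2\}$ we set
\[
t_r(L,T)=\sum_{i\geq r}\pi_i,\qquad a_r(T)=\sup_{T\leq L\leq16T}t_r(L,T).
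\]
We also set $\Delta(L)=E_1(L)-E_0(L)$ and $y(T)=e^{-T\Delta(T)}$.
\end{dfn}

The function $t_r(L,\cdot)$ is non-increasing, and
\begin{equation}\label{eq:square}
t_r(L,2T)\leq16\,t_r(L,T)^2\qquad\text{if }t_r(L,T)\leq1/2 .
\end{equation}
Let $d_2=1-\sum\pi_i^2$ and $d_3=1-3\sum\pi_i^2+2\sum\pi_i^3$. These are the probabilities that two, respectively three, independent samples from $\pi$ are distinct. Therefore
\begin{equation}\label{eq:distinct}
t_1\leq d_2\leq2t_1,\qquad t_1t_2\leq d_3\leq3t_2 .
\end{equation}

\begin{lem}\label{lem:extrap}
Let $a_r(T)\leq\delta\leq1/2$, $y=y(T)$, and $L=nT$ with real $n\in[1,32]$.
\begin{itemize}
\item[(A)] $d_{r+1}(L,T)\leq C\delta$.
\item[(B)] If $r=2$, then $d_2(L,T)=2y^n/(1+y^n)^2+O(\delta^{1/12})$. If moreover $n\leq16$, then $e^{-T\Delta(L)}=y^n+O(\delta^{1/24})$.
\end{itemize}
\end{lem}
\begin{proof}
For $j\in\{1,2,3\}$ and $n\geq1$ let $p_j(n)=Z(nT,jT)e^{jnTE_0(T)}$, so that $\sum\pi_i^j=p_j/p_1^j$. Exchanging space and time gives
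\[
p_j(n)=(\alpha_j^n+\beta_j^n)(1+O(\delta)),\qquad\alpha_j\geq\beta_j\geq0,\qquad\alpha_1=1 .
\]
Here $\beta_j=0$ if $r=1$, and $\beta_1=y$ if $r=2$. We have $1\leq p_1\leq C$ and $p_j\leq p_1^j$ for all $n$. Hence $\alpha_j\leq1$.

Up to $O(\delta)$, the function $d_{r+1}p_1^{r+1}$ is thus a linear combination of at most ten exponentials in $n$, with bases in $[0,1]$. Such a combination satisfies a monic linear recurrence of order ten with bounded coefficients. By~\eqref{eq:distinct} it is $O(\delta)$ on $[1,16]$. So it is $O(\delta)$ on $[1,32]$, which proves (A).

For $r=2$ we have shown that $p_1^3+2p_3=3p_1p_2+O(\delta)$. Hence the first twelve power sums of the two multisets
\[
\{1,y^3\}+3\{y,y^2\}+2\{\alpha_3,\beta_3\}\qquad\text{and}\qquad3\{\alpha_2,\beta_2,y\alpha_2,y\beta_2\}
\]
agree up to $O(\delta)$. Each multiset has twelve elements. By Newton's identities and the H\"older continuity of the roots of a polynomial, the elements can be matched within distance $C\delta^{1/12}$. Group all $24$ numbers into clusters by linking those within this distance. Each cluster contains equally many elements of the two multisets. Counting modulo three, it contains equally many elements of $\{1,y^3\}$ and of $\{\alpha_3,\beta_3\}$.

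It follows that $p_3=1+y^{3n}+O(\delta^{1/12})$. Then the relation between $p_1,p_2,p_3$ gives $p_2=1+y^{2n}+O(\delta^{1/12})$. This is the formula for $d_2$. For $n\leq16$ the same formula holds with $e^{-T\Delta(L)}$ in place of $y^n$, because $t_2(L,T)\leq\delta$. The inverse of $u\mapsto2u/(1+u)^2$ on $[0,1]$ is H\"older continuous with exponent $1/2$.
\end{proof}

\begin{thm}\label{thm:doubling}
There is $\delta_0>0$ with the following property. Let $a_2(T_0)\leq\delta_0$ for some $T_0>L_0$, and let $T_j=2^jT_0$. Then there are $r\in\{1,2\}$ and $\mu,\mu'>0$ such that $a_r(T_j)\leq e^{-\mu T_j}$ for large $j$. If $r=2$, then in addition $\Delta(L)\leq e^{-\mu'L}$ for large $L$.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:extrap}~(A), \eqref{eq:distinct} and~\eqref{eq:square}, there is $C_1\geq1$ such that
\begin{equation}\label{eq:one}
a_1(2T)\leq C_1a_1(T)^2\qquad\text{if }a_1(T)\leq\delta_1:=1/(2C_1).
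\end{equation}
Let $y_0=\delta_1/4$ and assume $a_2(T)\leq\delta_0$, with $\delta_0$ small. If $y(T)\leq y_0$, then Lemma~\ref{lem:extrap}~(B) gives $a_1(T)\leq\delta_1$. Iterating~\eqref{eq:one} then proves the theorem with $r=1$.

If $y(T)>y_0$, the same lemma gives $t_1(L,T)\geq y_0^{32}/8$ for $L\in[T,32T]$. By Item~(A) of the lemma and~\eqref{eq:distinct}, $t_2(L,T)\leq Ca_2(T)$ for these $L$. Hence
\begin{equation}\label{eq:two}
a_2(2T)\leq C_2a_2(T)^2\qquad\text{if }a_2(T)\leq\delta_0\text{ and }y(T)>y_0 .
\end{equation}
We take $\delta_0\leq1/(2C_2)$. It remains to treat the case in which $y(T_j)>y_0$ for all $j$. Then $a_2(T_j)\leq e^{-\mu T_j}$, and Lemma~\ref{lem:extrap}~(B) gives
\[
\Delta(L)/L=\Delta(T_j)/T_j+O(e^{-\mu T_j/24}),\qquad L\in[T_j,16T_j].
\]
So $\Delta(L)/L$ converges exponentially fast. The limit is zero, since $T_j\Delta(T_j)\leq\log(1/y_0)$.
\end{proof}

\section{Convergence of Schwinger functions}\label{sec:conv}

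By Theorem~\ref{thm:UV}, $S_\bT$ can be computed with the Hamiltonian cutoff along either period of $\bT$. We normalize $\sH$ to have ground state energy zero, and we denote by $\sE$ the projection onto its $r$ lowest states.

\begin{lem}\label{lem:momentum}
Let $r\in\{1,2\}$. Assume that $E_r(L)>E_{r-1}(L)$ and that $t_r(L,T)<1/100$ for some $T>L_0$. Then $\sP\sE=0$ for small $\varepsilon$.
\end{lem}
\begin{proof}
The range of $\sE$ is invariant under $\sP$ and under the spatial reflection. If $\sP\sE\neq0$, then $r=2$, and the two states have equal energies and momenta $\pm p$ with $p\in(\pi/L)\bZ\setminus\{0\}$. The ratio $\Tr e^{-T\sH+is\sP}/\Tr e^{-T\sH}$ is then within $1/50$ of $\cos(sp)$. So its negative part has mean at least $1/4$ over $s\in[0,2L]$. On the other hand, the ratio is bounded by one. By Theorem~\ref{thm:UV} and Lemma~\ref{lem:sym}~(B), it has a non-negative limit for each $s$ as $\varepsilon\searrow0$. Dominated convergence gives a contradiction for small $\varepsilon$.
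\end{proof}

\begin{thm}\label{thm:convergence}
Let $N\geq2$. If $Z>0$ and $a_2(T_0)\leq\delta_0$ for some $T_0>L_0$, then Items (A)--(C) of Theorem~\ref{thm:main} hold, with $\mu$ from Theorem~\ref{thm:doubling}. If $r=1$, then $S^+=S^-$.
\end{thm}
\begin{proof}
All bounds are in terms of $\|F\|$, so it suffices to consider compactly supported observables. In this proof $c$ may depend on the model.

\emph{Convergence.} Choose $T_j\in[L/4,L/2]$. For large $L$, Theorem~\ref{thm:doubling} gives, in the trace norm,
\[
\limsup_{\varepsilon\searrow0}\|e^{-t\sH}-\sE\|_1\leq e^{-cL},\qquad L/2\leq t\leq2L .
\]
It also gives $\liminf_{L\to\infty}(E_r(L)-E_0(L))\geq\mu$. By~\eqref{eq:hat} and Lemma~\ref{lem:momentum}, the values $S_\bT(F)$ for tori with periods $(0,L)$ and $(T,s)$ agree up to $O(e^{-cL})$, for all $T\in[2L/3,2L]$ and all $s$. For $L'\in[L,3L/2]$ we can pass from $\bT_L$ to $\bT_{L'}$ by changing one side at a time. This proves (A).

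Next consider a rhombic torus with side $L$ and angle $\theta\in[\pi/3,\pi/2]$. Taking its first period as space, we see that $S_\bT$ tends to $S$. Taking its second period as space, we see that $S_\bT$ tends to $S$ rotated by $\theta$. These angles generate all rotations, so $S$ is rotation invariant.

\emph{The phases.} Choose an orthonormal basis in the range of $\sE$. Let $\varpi(F)$ be the limit of the $r\times r$ matrices $\sE\hat F\sE$ along ultrafilters, first as $\varepsilon\searrow0$ and then as $L=8T_j\to\infty$. In this limit $\sH$ and $\sP$ vanish on the range of $\sE$. Hence $\varpi$ does not depend on the strip in~\eqref{eq:hat} and is translation invariant. We have
\[
S=r^{-1}\tr\varpi,\qquad\varpi(1)=1,\qquad\|\varpi(F)\|_{\rm op}\leq\|F\|,\qquad\varpi(\Theta F)=\varpi(F)^*,
\]
and $\varpi(F\,\Theta F)\geq0$ for $F$ supported in $x_0>0$. If the time components of $x^1,\dots,x^k$ decrease in steps of at least $t$, then the spectral gap gives
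\begin{equation}\label{eq:product}
\varpi(F^1_{x^1}\cdots F^k_{x^k})=\varpi(F^1)\cdots\varpi(F^k)+O(e^{-\mu t}).
\end{equation}

Let all differences of the time components and of the space components of the $x^i$ tend to infinity, with the order of the space components fixed. Apply~\eqref{eq:product} after a rotation by $\pi/2$. It shows that $S(F^1_{x^1}\cdots F^k_{x^k})$ has a limit which does not depend on the order of the times. Therefore
\[
\tr\big(\varpi(F^1)\varpi(F^2)K\big)=\pm\tr\big(\varpi(F^2)\varpi(F^1)K\big)
\]
for all $K$ in the $*$-algebra generated by the range of $\varpi$. The sign is negative exactly when $F^1$ and $F^2$ both have odd degree. The trace is faithful, so $\varpi(F^1)\varpi(F^2)=\pm\varpi(F^2)\varpi(F^1)$. Taking $F^2=\Theta F^1$ shows that $\varpi$ vanishes in odd degrees.

The range of $\varpi$ thus consists of commuting normal matrices. We diagonalize them simultaneously and call the diagonal entries $S^\pm$. If $r=1$, we set $S^\pm=S$. These functionals are normalized, bounded, translation invariant and reflection positive. They satisfy (C) in the time direction.

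\emph{Invariance of the phases.} For $F$ of even degree and $x$ with $x_0\neq0$, Eq.~\eqref{eq:product} gives
\[
S^+(F)^2+S^-(F)^2=2\lim_{t\to\infty}S(F_{tx}F).
\]
Hence the unordered pair $\{S^+(F),S^-(F)\}$ is unchanged by a rotation of $F$, and by any internal symmetry of $S$. A vector space is not a union of two proper subspaces. So each such symmetry either fixes both $S^\pm$ or exchanges them. Every rotation and every element of $U(N)$ is a square, and therefore fixes both. This proves (B), and (C) in all directions.
\end{proof}

\begin{thm}\label{thm:final}
Let $N\geq N_0$, let $\lambda$ and $m=h\lambda M$ be as in Lemma~\ref{lem:gap}, and rescale lengths so that $1/M$ becomes one. Then the hypotheses of Theorem~\ref{thm:convergence} hold with $T_0=\ell$, and Items (D) and (E) of Theorem~\ref{thm:main} are true.
\end{thm}
\begin{proof}
The rescaling preserves the form of~\eqref{eq:model}. By Theorem~\ref{thm:small}~(A), $Z>0$ and $d_3(L,\ell)=\Ninf$ for $L\in[\ell,16\ell]$. Since $t_2^2\leq d_3$, we get $a_2(\ell)=\Ninf$.

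If $h\geq M^{1/10}=N^{-1/1000}$, we get in the same way $a_1(\ell)=\Ninf$. By~\eqref{eq:one}, $a_1(T_j)\leq(C_1a_1(\ell))^{2^j}$. So $r=1$, and we can take $\mu=1/\ell$. Doubling one side at a time, as in the proof of (A), gives
\begin{equation}\label{eq:compare}
S(F)=S_{\bT_{8\ell}}(F)+\Ninf\qquad\text{for }F\in\{O_\Phi,O_\Phi^2\}.
\end{equation}
Thus (E) for $h>0$ follows from Theorem~\ref{thm:small}~(B).

Let $h=0$. We must show that the two lowest levels do not separate on larger scales. Take $\Phi_0=f\otimes f$ with a real scalar $f\neq0$, and let $\mathcal O=O_{\Phi_0}$. This observable is odd under the chiral transformation, and $c_0:=\tr(G_+\Phi_0)=2\langle f,(1-\Delta)^{-1}f\rangle>0$. Define
\[
K_j(t,x)=S_{\bT_{8T_j}}(\mathcal O_{(t,x)}\mathcal O),\quad t,x\in[2T_j,4T_j],\qquad A_j=K_j(4T_j,4T_j).
\]
Let $\eta_j=(C_2a_2(\ell))^{2^j}/C_2$, so that $\sum_j\eta_j^{1/24}=\Ninf$. We prove by induction that
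\begin{equation}\label{eq:induction}
a_2(T_j)\leq\eta_j,\qquad y(T_j)\geq\tfrac12,\qquad|A_j-A_0|\leq C\sum_{i<j}\eta_i^{1/24}.
\end{equation}
By Theorem~\ref{thm:small}~(A),~(C), we have $d_2(\ell,\ell)=1/2+\Ninf$ and $A_0=c_0^2+o(1)$. In particular, \eqref{eq:induction} holds for $j=0$.

Assume~\eqref{eq:induction} and write $T=T_j$. By Lemmas~\ref{lem:extrap}~(B) and~\ref{lem:momentum}, the two lowest states on each circle of length $L\in[T,16T]$ have momentum zero. Choose them to be eigenvectors of the chiral transformation. Then $\hat{\mathcal O}$ has no diagonal matrix elements between them. Keeping only these two states in both time intervals, we obtain
\[
K_j(t,x)=A_j\cosh\big((4T-t)\Delta(8T)\big)+O(\eta_j).
\]
So $K_j$ is independent of $x$ up to $O(\eta_j)$. Exchanging space and time, it is also independent of $t$ up to $O(\eta_j)$. Since $|A_j|\geq c_0^2/2$, this forces $T\Delta(8T)=O(\eta_j^{1/2})$.

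By Lemma~\ref{lem:extrap}~(B), $T\Delta(L)=O(\eta_j^{1/24})$ for all $L\in[T,16T]$. In particular, $y(2T)\geq1/2$. Moreover, for $L,t\in[T,16T]$ and small $\varepsilon$ we have $\|e^{-t\sH}-\sE\|_1=O(\eta_j^{1/24})$. So we can double the side of the torus and the separation of the two observables, first in time and then in space, with an error $O(\eta_j^{1/24})$. Together with~\eqref{eq:two}, this proves~\eqref{eq:induction} for $j+1$.

Consequently $r=2$, we can take $\mu=1/\ell$, and~\eqref{eq:compare} holds. The same doubling applies to $(O_\Phi)_{(t,x)}\mathcal O$ for every odd $\Phi$. With Theorem~\ref{thm:small}~(C) it gives
\begin{equation}\label{eq:order}
\tfrac12\sum_\pm S^\pm(O_\Phi)S^\pm(\mathcal O)=c_0\tr(G_+\Phi)+o(1).
\end{equation}
Since $r_\varepsilon=0$, the functional $S$ is chirally invariant and $S(\mathcal O)=0$. Taking $\Phi=\Phi_0$ in~\eqref{eq:order}, we can label the phases so that $S^\pm(\mathcal O)=\pm(c_0+o(1))$. Hence $S^+\neq S^-$. The chiral transformation cannot fix $S^+$, so it exchanges the two phases. This proves (D).

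For odd $\Phi$, Item (E) follows from~\eqref{eq:order}. For even $\Phi$, the functionals $S^+$ and $S$ agree on $O_\Phi$ and $O_\Phi^2$. So (E) follows from~\eqref{eq:compare} and Theorem~\ref{thm:small}~(B).
\end{proof}

\begin{thebibliography}{FMRS86}
\small
\bibitem[Bar16]{Bar16} A.~Barvinok, \emph{Combinatorics and Complexity of Partition Functions}, Springer, 2016.
\bibitem[Dim24]{Dim24} J.~Dimock, Correlation functions for the Gross--Neveu model, arXiv:2406.16799.
\bibitem[DR00]{DR00} M.~Disertori, V.~Rivasseau, Continuous constructive fermionic renormalization, Ann. Henri Poincar\'e 1 (2000) 1.
\bibitem[Duc24]{Duc24} P.~Duch, Construction of Gross--Neveu model using Polchinski flow equation, arXiv:2403.18562.
\bibitem[DY24]{DY24} J.~Dimock, C.~Yuan, Structural stability of the RG flow in the Gross--Neveu model, Ann. Henri Poincar\'e 25 (2024) 5113.
\bibitem[FG26]{FG26} S.~Fabbri, L.~Goller, Chiral long-range order in three Euclidean lattice Gross--Neveu models, arXiv:2606.13075.
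\bibitem[FMRS86]{FMRS86} J.~Feldman, J.~Magnen, V.~Rivasseau, R.~S\'en\'eor, A renormalizable field theory: the massive Gross--Neveu model in two dimensions, Commun. Math. Phys. 103 (1986) 67.
\bibitem[GK85]{GK85} K.~Gaw\k{e}dzki, A.~Kupiainen, Gross--Neveu model through convergent perturbation expansions, Commun. Math. Phys. 102 (1985) 1.
\bibitem[GMR21]{GMR21} A.~Giuliani, V.~Mastropietro, S.~Rychkov, Gentle introduction to rigorous renormalization group: a worked fermionic example, JHEP 01 (2021) 026.
\bibitem[GN74]{GN74} D.~Gross, A.~Neveu, Dynamical symmetry breaking in asymptotically free field theories, Phys. Rev. D 10 (1974) 3235.
\bibitem[Gro26]{Gro26} T.~Grover, Extensions of the Haldane gap proof: higher dimensions, near degeneracy, fermions and tensor-network states, arXiv:2611.07400.
\bibitem[Juc74]{Juc74} A.-A.~A.~Jucys, Symmetric polynomials and the center of the symmetric group ring, Rep. Math. Phys. 5 (1974) 107.
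\bibitem[KMR95]{KMR95} C.~Kopper, J.~Magnen, V.~Rivasseau, Mass generation in the large $N$ Gross--Neveu model, Commun. Math. Phys. 169 (1995) 121.
\bibitem[KS81]{KS81} N.~Kawamoto, J.~Smit, Effective Lagrangian and dynamical symmetry breaking in strongly coupled lattice QCD, Nucl. Phys. B 192 (1981) 100.
\bibitem[Les87]{Les87} A.~Lesniewski, Effective action for the Yukawa$_2$ quantum field theory, Commun. Math. Phys. 108 (1987) 437.
\bibitem[LSZ08]{LSZ08} P.~Littelmann, H.-J.~Sommers, M.~R.~Zirnbauer, Superbosonization of invariant random matrix ensembles, Commun. Math. Phys. 283 (2008) 343.
\bibitem[OAI26]{OAI26} OpenAI, The periodic spin-one Haldane gap, preprint, github.com/openai/math, 2026.
\bibitem[OS73]{OS73} K.~Osterwalder, R.~Schrader, Axioms for Euclidean Green's functions I, II, Commun. Math. Phys. 31 (1973) 83 and 42 (1975) 281.
\bibitem[PS08]{PS08} W.~de~Siqueira~Pedra, M.~Salmhofer, Determinant bounds and the Matsubara UV problem of many-fermion systems, Commun. Math. Phys. 282 (2008) 797.
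\bibitem[Riv00]{Riv00} V.~Rivasseau, Constructive field theory and applications: perspectives and open problems, arXiv:math-ph/0006017.
\bibitem[Sal99]{Sal99} M.~Salmhofer, \emph{Renormalization: An Introduction}, Springer, 1999.
\end{thebibliography}

\end{document}
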